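\documentclass[a4paper,12pt]{amsart}
\usepackage{times,a4wide,mathrsfs}
\usepackage{amsmath,amssymb}

\newcommand{\D}{\mathbb{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ht}{{\mathscr{H}}^2}
\newcommand{\Real}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem1p}{Theorem 1'}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}

\begin{document}

\title{Zeros of Dirichlet series and the closed span of dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ht$ be the Hilbert space of Dirichlet series $f=\sum_n a_n n^{-s}$ with square summable coefficients, and let $[f]$ be the closed span of the functions $n^{-s}f$. It is shown that if $\sum_n|a_n|^2n^{\epsilon}<\infty$ for some $\epsilon>0$, then $[f]$ consists of exactly those series whose Bohr lift vanishes on the zero divisor of the Bohr lift of $f$. This describes the closed span in $L^2(0,1)$ of the dilations $\varphi(nx)$, and solves the completeness problem of Wintner and Beurling, for every $\varphi$ in a Sobolev space of positive order. For completeness alone, the hypothesis is relaxed to an optimal quasianalyticity condition. The discontinuous functions of bounded variation with complete dilations are then described in terms of Dirichlet $L$-functions. In particular, Kozlov's problem is settled: the dilations of the indicator function of $(0,\theta)$ are complete if and only if $\theta$ is $1/2$, $2/3$, or $1$.
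\end{abstract}

\maketitle

\section{Introduction}

Let $f$ belong to the space
\[ \Ht=\Big\{f(s)=\sum_{n=1}^\infty a_n n^{-s}:\ \sum_{n=1}^\infty |a_n|^2<\infty\Big\}, \]
and let $[f]$ be the closed linear span of the functions $n^{-s}f(s)$, $n\ge1$. We ask to what extent $[f]$ is determined by zeros. The zeros in question are those of the Bohr lift
\[ F(z)=\sum_{n=1}^\infty a_n z(n), \qquad z(n)=\prod_j z_j^{\nu_j}\ \text{ for }\ n=\prod_j p_j^{\nu_j}, \]
where $p_j$ is the $j$th prime. We regard $F$ as an element of $L^2(\T^\infty)$. Keeping only the terms that involve no other variables than $z_1,\dots,z_N$, we get a function $F_N$ which is analytic in the open polydisk $\D^N$. The letters $G$ and $G_N$ have the same meaning for a series $g$. Our main result is the following.

\begin{theorem}\label{one}
Suppose that $f(s)=\sum_n a_nn^{-s}$ satisfies $\sum_n|a_n|^2n^\epsilon<\infty$ for some $\epsilon>0$. Then a function $g$ in $\Ht$ belongs to $[f]$ if and only if, for every $N$, there is an analytic function $H_N$ in $\D^N$ such that $G_N=H_NF_N$.
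\end{theorem}

We call $f$ \emph{cyclic} if $[f]=\Ht$, and we call $F$ \emph{zero-free} if no $F_N$ has a zero in $\D^N$. The case $g=1$ of the theorem says that $f$ is cyclic if and only if $F$ is zero-free.

The interest of $[f]$ comes from a problem of Wintner \cite{W} and Beurling \cite{B}. Extend a function $\varphi(x)=\sqrt2\sum_n a_n\sin\pi nx$ in $L^2(0,1)$ so that it is odd and has period $2$. When is the system $\varphi(nx)$, $n\ge1$, complete in $L^2(0,1)$? The unitary map $\varphi\mapsto f$ takes the closed span of this system onto $[f]$, and the question was one of the reasons for introducing $\Ht$ in \cite{HLS}. The hypothesis of Theorem~\ref{one} means that $\varphi$ lies in a Sobolev space of positive order. It holds, for instance, if $\varphi$ is H\"older continuous or of bounded variation on $[0,1]$.

The ``only if'' part of Theorem~\ref{one} is valid for every $f$ in $\Ht$, since principal ideals of analytic functions in $\D^N$ are closed under locally uniform convergence. For $g=1$ it is Beurling's necessary condition for completeness. Neuwirth, Ginsberg, and Newman \cite{NGN} proved that this condition is sufficient for Dirichlet polynomials, and Nikolski \cite{N} did so when $F$ depends on finitely many variables and is analytic on the closed polydisk. Other criteria, found in \cite{HLS,N,DG1}, rely on assumptions such as boundedness of $F$, integrability of a power of $1/F$, or a product structure. Step functions with jumps at rational points were treated by Dan and Guo \cite{DG2}. As far as we know, sufficiency was open even for functions of bounded variation. The lift of such a function may be unbounded and depend on all the variables, and its zeros may approach $\T^\infty$.

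Our starting point is Seip's paper \cite{S}, which identifies the bounded sequences on which functions in $\Ht$ can vanish. The obstacle stressed there is that zeros cannot be divided out within $\Ht$. We divide them out on one analytic disk at a time. The price is a factor that is unbounded as a function of the disk, and we pay it with the gain of integrability provided by the embeddings in the last section of \cite{S}. The approximating functions are dilations of $G_N/F_N$, a device that goes back to \cite{NGN} in this context.

Theorem~\ref{one} is proved in the next section, along with a version that refers only to the zeros of $f(s)$ itself. In Section~3 we determine how much smoothness is needed for Beurling's condition to imply cyclicity. It suffices that $\sum_n|a_n|^2\exp(\epsilon\sqrt{\log n})<\infty$, while no smaller power of $\log n$ will do. Below this threshold, cyclicity is not decided by zeros, and we do not characterize it. Section~4 gives an arithmetic description of the discontinuous functions of bounded variation with complete dilations.

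\section{Proof of Theorem~\ref{one}}

We write $\|\cdot\|_p$ for the norm of $L^p(\T^\infty)$, $d(n)$ for the number of divisors of $n$, and $\Omega(n)$ for the number of prime factors of $n$ counted with multiplicity. The letter $C$ stands for constants that may change from line to line. The following is Lemma~8 of \cite{S}.

\begin{lemma}\label{embed}
If $\alpha$ is a nonnegative integer, then $\|F\|_{2^{\alpha+1}}^2\le\sum_n|a_n|^2[d(n)]^\alpha$.
\end{lemma}

Suppose that $P$ involves only monomials $z(n)$ with $\Omega(n)\le j$. Since $d(n)\le2^{\Omega(n)}$, the case $\alpha=1$ and H\"older's inequality give the familiar hypercontractive estimate (cf.~\cite{Ba})
\begin{equation}\label{hyper}
\|P\|_p\le 2^{\theta j/2}\|P\|_2,\qquad \frac1p=\frac12-\frac\theta4,\quad 0\le\theta\le1 .
\end{equation}

Membership in $[f]$ will always be established in the following way.

\begin{lemma}\label{weak}
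Let $f$ and $g$ be in $\Ht$. Suppose that, for $1/4\le r<1$ and $N\ge N_0$, we have a function $Q_{N,r}$ analytic in a neighborhood of the closure of $\D^N$, and that
\begin{itemize}
\item[(i)] $Q_{N,r}$ is the restriction of $Q_{N+1,r}$ to $z_{N+1}=0$, and $Q_{N,r}F_N\to G_N$ locally uniformly in $\D^N$ when $r\to1$;
\item[(ii)] $\sup_r\limsup_{N\to\infty}\|Q_{N,r}F\|_2<\infty$.
\end{itemize}
Then $g$ belongs to $[f]$.
\end{lemma}

\begin{proof}
The Taylor series of $Q_{N,r}$ converges uniformly on $\T^N$, so $Q_{N,r}F$ is the lift of an element of $[f]$. By (ii), these functions are bounded in norm along some sequence with $r\to1$ and $N\to\infty$. By (i), each of their Taylor coefficients tends to the corresponding coefficient of $G$. Hence they converge weakly to $G$, and $[f]$ is weakly closed.
\end{proof}

The next lemma contains the division argument. Its first estimate is a standard minimum modulus bound. The point of the second is that the factor $M^C$ multiplies only values taken well inside the disk.

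\begin{lemma}\label{divide}
Let $R>1$ and $M\ge2$. Suppose that $h$ is analytic in $|\lambda|<R$, with $|h|\le M$ and $|h(0)|=1$. Let $u$ be analytic in $\D$, and set $v=uh$. Then
\begin{equation}\label{minmod}
\max_{|\lambda|\le a}|u(\lambda)|\le M^{C}\max_{|\lambda|=b}|v(\lambda)|,\qquad 0<a<b<1,
\end{equation}
where $C$ depends only on $R$, $a$, and $b$. If $v$ is in $H^2(\D)$, then
\begin{equation}\label{key}
\int_{\T}|h(\zeta)u(r\zeta)|^2\,\frac{|d\zeta|}{2\pi}\le\|v\|_{H^2(\D)}^2+M^{C}\max_{|\lambda|=1/2}|v(\lambda)|^2,\qquad 1/4\le r<1,
\end{equation}
where $C$ depends only on $R$.
\end{lemma}

\begin{proof}
Set $R_1=(1+R)/2$, and let $\lambda_1,\dots,\lambda_m$ be the zeros of $h$ in $|\lambda|\le R_1$. By Jensen's formula, $m\le C\log M$. Write $h=h_0\prod_i(\lambda-\lambda_i)$. Then $|h_0(0)|\ge R_1^{-m}$, and the maximum principle gives $|h_0|\le M(R-R_1)^{-m}$. Applying the Borel--Carath\'eodory inequality to $\log(h_0/h_0(0))$ in $|\lambda|<R_1$, we obtain
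\begin{equation}\label{hzero}
|h_0|\ge M^{-C}\quad\text{and}\quad |h_0'/h_0|\le C\log M\qquad\text{in }\D .
\end{equation}

We pass from $v/h_0$ to $u$ in two steps. First divide by the factors $\lambda-\lambda_i$ with $|\lambda_i|\le(a+b)/2$, and use the maximum principle in $|\lambda|\le b$. Then restrict to $|\lambda|\le a$ and divide by the remaining factors. Each factor costs at most $2/(b-a)$, and \eqref{minmod} follows.

To prove \eqref{key}, we reflect the zeros that lie in $\D$ and set
\[ \tilde h(\lambda)=h_0(\lambda)\prod_{|\lambda_i|<1}(1-\overline{\lambda_i}\lambda)\prod_{|\lambda_i|\ge1}(\lambda-\lambda_i). \]
The quotient $h/\tilde h$ is a finite Blaschke product. Thus $|\tilde h|\le M$ in $\D$, and $u\tilde h=\sum_jc_j\lambda^j$ has the same $H^2$ norm as $v$. A linear polynomial $L$ without zeros in $\D$ satisfies $\Real(\lambda L'/L)\le1/2$ there. In view of \eqref{hzero}, we therefore have $\Real(\lambda\tilde h'/\tilde h)\le\kappa$ in $\D$, where $\kappa=C\log M$. Integration along a radius gives
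\[ |h(\zeta)|=|\tilde h(\zeta)|\le r^{-\kappa}|\tilde h(r\zeta)|,\qquad |\zeta|=1. \]
Hence the left-hand side of \eqref{key} is at most
\[ \sum_j|c_j|^2r^{2(j-\kappa)}\le\sum_j|c_j|^2\big(1+4^{2(\kappa-j)}\big)\le\|v\|_{H^2(\D)}^2+4^{2\kappa}M^2\max_{|\lambda|=1/4}|u(\lambda)|^2 . \]
We finish by using \eqref{minmod} with $a=1/4$ and $b=1/2$.
\end{proof}

\begin{proof}[Final part of the proof of Theorem~\ref{one}]
Assume that $G_N=H_NF_N$ for every $N$. The case $f=0$ is trivial. Let $n_0$ be the least $n$ with $a_n\ne0$, and normalize so that $a_{n_0}=1$. We consider only $N$ so large that $F_N$ contains the monomial $z(n_0)$.

We first choose the analytic disks. Let $\ell$ be the completely additive function with $\ell(p)=\lceil K\log p\rceil$ for primes $p$, where $K\ge1$ and $K\log(1+1/n_0)>\Omega(n_0)$. Then
\[ \Omega(n)\le\ell(n)\le(K+2)\log n, \]
and $\ell(n)>j_0:=\ell(n_0)$ for all $n>n_0$. Write $\lambda\cdot z=(\lambda^{\ell(p_j)}z_j)_j$. Let $P_{j,N}$ and $S_{j,N}$ be the parts of respectively $F_N$ and $G_N$ made up of the monomials $z(n)$ with $\ell(n)=j$. Thus
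\[ F_N(\lambda\cdot z)=\sum_jP_{j,N}(z)\lambda^j,\qquad G_N(\lambda\cdot z)=\sum_jS_{j,N}(z)\lambda^j . \]

Since $[d(n)]^\alpha\le C_\alpha n^{\epsilon/2}$, Lemma~\ref{embed} shows that $\|F-F_N\|_q\to0$ and
\[ \|P_{j,N}\|_q^2\le C_q\,e^{-\epsilon j/(2K+4)} \]
for every finite $q$. We may therefore fix $R>1$ such that the functions $M_N=2+\sum_jR^j|P_{j,N}|$ satisfy
\begin{equation}\label{MN}
\sup_N\|M_N\|_q<\infty\qquad\text{for every }q<\infty .
\end{equation}
For $0<b<1$, set $V_{N,b}=\sum_jb^j|S_{j,N}|$. Using \eqref{hyper} with $\theta>0$ so small that $b2^{\theta/2}<1$, we see that $V_{N,b}$ is bounded in $L^p$ for some $p>2$, uniformly in $N$. Combined with \eqref{MN} and H\"older's inequality, this yields a number $p(b)>2$ such that
\begin{equation}\label{gain}
\sup_N\big\|M_N^{A}\,V_{N,b}\big\|_{p(b)}<\infty\qquad\text{for every }A>0 .
\end{equation}

Now set $Q_{N,r}(z)=H_N(r\cdot z)$. Condition (i) of Lemma~\ref{weak} holds, because $H_N$ is uniquely determined when $F_N\not\equiv0$. For almost every $z$ in $\T^N$, Lemma~\ref{divide} applies with $M=M_N(z)$ and
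\[ h(\lambda)=\lambda^{-j_0}F_N(\lambda\cdot z),\qquad u(\lambda)=H_N(\lambda\cdot z),\qquad v(\lambda)=\lambda^{-j_0}G_N(\lambda\cdot z). \]
We integrate \eqref{key} with respect to $z$. Since $z\mapsto\zeta\cdot z$ preserves Haar measure, we get
\[ \|Q_{N,r}F_N\|_2^2\le\|G\|_2^2+4^{j_0}\big\|M_N^CV_{N,1/2}\big\|_2^2 . \]
By \eqref{gain}, the right-hand side is bounded independently of $N$ and $r$.

It remains to replace $F_N$ by $F$. Fix $r$, and choose $b$ with $r<b<1$. By \eqref{minmod}, we have $|Q_{N,r}|\le b^{-j_0}M_N^{C}V_{N,b}$ on $\T^N$, where $C$ now depends on $r$ and $b$. So $Q_{N,r}$ is bounded in $L^{p(b)}$, uniformly in $N$. As $\|F-F_N\|_q\to0$ for every finite $q$, H\"older's inequality gives $\|Q_{N,r}(F-F_N)\|_2\to0$ when $N\to\infty$. Thus condition (ii) of Lemma~\ref{weak} holds as well.
\end{proof}

When the series converge absolutely for $\sigma=\Real s>0$, the Bohr lift can be removed from the statement.

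\begin{theorem1p}
Let $f$ be as in Theorem~\ref{one}, with $a_1\neq0$, and let $g$ be in $\Ht$. Suppose that both series converge absolutely for $\sigma>0$. Then $g$ belongs to $[f]$ if and only if $g/f$ is analytic in the half-plane $\sigma>0$.
\end{theorem1p}

\begin{proof}
Under the substitution $z_j=p_j^{-s}$, the functions $F_N$ and $G_N$ converge to $f$ and $g$ locally uniformly in $\sigma>0$. If $g$ is in $[f]$, then their quotients are analytic and converge uniformly on every circle that avoids the zeros of $f$. Hence $g/f$ is analytic.

Conversely, suppose that $g/f$ is analytic. Choose $\sigma_1>1$ such that $\sum_{n\ge2}|a_n|n^{-\sigma_1}\le|a_1|/2$. For $\sigma\ge\sigma_1$, we may expand $g/f$ in an absolutely convergent series $\sum_nc_nn^{-s}$. Given $0<\delta<1$, we apply \eqref{minmod} to $f/f(\sigma_1+it)$ and $g/f$ in the disks with center $\sigma_1+it$ and radius $\sigma_1-\delta/2$. This shows that $g/f$ is bounded in $\sigma\ge\delta$. Shifting the line of integration in the mean value formula for $c_n$, we get $c_n=O(n^\delta)$ for every $\delta>0$. Therefore $\sum_nc_nz(n)$ converges in each $\D^N$ and defines the function $H_N$ required in Theorem~\ref{one}.
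\end{proof}

\section{Zero-free functions and quasianalyticity}

For cyclicity, much less smoothness is needed. We measure it by the numbers
\[ m_k(f)=\Big(\sum_{n=1}^\infty|a_n|^2[\Omega(n)]^{2k}\Big)^{1/2},\qquad k\ge1 . \]

\begin{theorem}\label{two}
Suppose that $m_k(f)$ is finite for every $k$ and that
\begin{equation}\label{carleman}
\sum_{k=1}^\infty[m_k(f)]^{-1/(2k)}=\infty .
\end{equation}
Then $f$ is cyclic if and only if $F$ is zero-free.

On the other hand, if $(\rho_k)$ is a nondecreasing sequence of positive numbers with $\sum_k1/\rho_k<\infty$, then there is a noncyclic $f$ such that $F$ is zero-free and $[m_k(f)]^{1/(2k)}=O(\rho_k)$.
\end{theorem}

Condition \eqref{carleman} holds if $\sum_n|a_n|^2\exp\big(\epsilon\sqrt{\Omega(n)}\big)<\infty$, since then $[m_k(f)]^{1/(2k)}=O(k)$. Recall here that $\Omega(n)\le\log n/\log2$. The examples in the second part are power series in $2^{-s}$, for which this last bound is an equality. Given $0<\gamma<1/2$, the choice $\rho_k=k^a$ with $1<a<1/(2\gamma)$ therefore produces a noncyclic $f$ with zero-free lift and $\sum_n|a_n|^2\exp((\log n)^\gamma)<\infty$.

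In one variable, \eqref{carleman} is the classical condition for quasianalyticity in the disk \cite{C,Ko}. The theorem says that nothing more is needed in infinitely many variables. Its proof rests on the fact that $[f]$ contains all the radial derivatives of a smooth zero-free function. This should be compared with Caughran's theorem \cite{Ca} that the singular inner factor of a function in $\D$ divides its derivative when the latter is in $H^1$. We begin with an estimate in one variable.

\begin{lemma}\label{slice}
Let $k\ge1$. Suppose that $h$ is analytic and without zeros in $\D$, that $h(0)=1$, and that $|h^{(i)}|\le M$ in $\D$ for $0\le i\le2k$. Then, for $0<r<1$,
\begin{equation}\label{twobounds}
\left|\frac{h^{(k)}(r)}{h(r)}\right|\le C\,\frac{(\log eM)^k}{(1-r)^{2k}}\qquad\text{and}\qquad
\left|h(1)\frac{h^{(k)}(r)}{h(r)}\right|\le CM(\log eM)^k,
\end{equation}
where $C$ depends only on $k$.
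\end{lemma}

\begin{proof}
Set $\delta=1-r$, and let $\Delta$ and $\Delta'$ be the disks with center $r$ and respective radii $\delta$ and $\delta/2$. The function $w=\log(M/h)$ has nonnegative real part, so $\Real w(r)\le2\delta^{-1}\log M$ by Harnack's inequality. Carath\'eodory's coefficient estimate in $\Delta$ gives
\[ |w^{(i)}(r)|\le 4\,i!\,\delta^{-i-1}\log M\le4\,i!\,(\delta^{-2}\log eM)^i,\qquad i\ge1. \]
Since $h^{(k)}/h$ is a linear combination of products of derivatives of $w$ of total order $k$, the first bound follows.

Set $B=\sup_\Delta|h|$, so that $|h(1)|\le B$. If $B\le4^{k+1}M\delta^{2k}$, then the second bound is a consequence of the first. Suppose that $B>4^{k+1}M\delta^{2k}$, and let $T$ be the Taylor polynomial of $h$ at $r$ of degree $2k-1$. We have $|h-T|\le M\delta^{2k}$ in $\Delta$ and $\sup_\Delta|T|\le4^k\sup_{\Delta'}|T|$. Hence
\[ B\le4^k\sup_{\Delta'}|h|+(4^k+1)M\delta^{2k}\le4^k\sup_{\Delta'}|h|+B/2 . \]
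Harnack's inequality for $\log(B/|h|)$ in $\Delta$ now yields $B/|h(r)|\le(2\cdot4^k)^3$. Thus $|h(1)|\le C|h(r)|$, and the second bound follows since $|h^{(k)}(r)|\le M$.
\end{proof}

\begin{lemma}\label{derivatives}
If $F$ is zero-free and all the numbers $m_k(f)$ are finite, then $\sum_na_n[\Omega(n)]^kn^{-s}$ belongs to $[f]$ for every $k\ge1$.
\end{lemma}

\begin{proof}
We may assume that $a_1=1$. This time we let $P_j$ and $P_{j,N}$ be the ordinary homogeneous parts of degree $j$ of $F$ and $F_N$. By assumption, $\|P_j\|_2$ decays faster than any power of $j$. Fix $k\ge1$. It is enough to show that $[f]$ contains the series $g$ with lift
\[ G=\sum_j j(j-1)\cdots(j-k+1)P_j . \]
Set $Q_{N,r}(z)=G_N(rz)/F_N(rz)$. Condition (i) of Lemma~\ref{weak} is clear, and we turn to (ii).

The functions $M_N=\sum_j(j+1)^{2k}|P_{j,N}|$ are at least $1$ and bounded in $L^2$. Set $L_N=\log eM_N$. Since $\log x\le(q/2)x^{2/q}$, we have $\|L_N\|_q\le Cq$ for $q\ge2$, uniformly in $N$. If $P$ is homogeneous of degree $j$, then H\"older's inequality and \eqref{hyper} with $\theta=1/(j+1)$ give
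\begin{equation}\label{logs}
\|PL_N^k\|_2\le\sqrt2\,\|P\|_2\,\|L_N\|_{4k(j+1)}^k\le C(j+1)^k\|P\|_2 .
\end{equation}

For almost every $z$ in $\T^N$, Lemma~\ref{slice} applies to $h(\lambda)=F_N(\lambda z)$ with $M=M_N(z)$. We have $h(1)=F_N(z)$ and $Q_{N,r}(z)=r^kh^{(k)}(r)/h(r)$. The second bound in \eqref{twobounds} and \eqref{logs} show that
\[ \|Q_{N,r}F_N\|_2\le C\|M_NL_N^k\|_2\le C\sum_j(j+1)^{3k}\|P_j\|_2 , \]
which is a finite bound independent of $N$ and $r$. The first bound in \eqref{twobounds} and \eqref{logs} give
\[ \|Q_{N,r}(F-F_N)\|_2\le C(1-r)^{-2k}\sum_j(j+1)^k\|P_j-P_{j,N}\|_2 . \]
For fixed $r$, this tends to $0$ when $N\to\infty$, by dominated convergence.
\end{proof}

\begin{proof}[Final part of the proof of Theorem~\ref{two}]
Assume that $F$ is zero-free and nonconstant and that \eqref{carleman} holds. Let $\sum_nb_nn^{-s}$ be orthogonal to $[f]$, and set
\[ U(x)=\sum_{n=1}^\infty a_n\overline{b_n}\cos\big(x\sqrt{\Omega(n)}\big),\qquad x\in\RR . \]
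This function is even, and by Lemma~\ref{derivatives} it vanishes at $0$ with all its derivatives. We have $|U^{(i)}|\le CA_i$, where $A_i=(\sum_n|a_n|^2[\Omega(n)]^i)^{1/2}$. The sequence $(A_i)$ is logarithmically convex, and $\sum_iA_i^{-1/i}=\infty$ because $A_{2k}=m_k(f)$. By the Denjoy--Carleman theorem \cite[Theorem~19.11]{R}, $U$ vanishes identically. Its mean value over $\RR$ is $a_1\overline{b_1}$, and $a_1\ne0$, so $b_1=0$. Thus $1$ belongs to $[f]$, and $f$ is cyclic.

For the second part, we set $f(s)=h(2^{-s})$, where
\[ h(z)=e^{-v}\prod_{j=1}^\infty\Big(1+\frac v{\rho_j}\Big)^{-2},\qquad v=\frac2{1-z}. \]
Then $h$ has no zeros in $\D$. It is the product of a bounded function and the singular inner function $e^{1-v}$, so $f$ is not cyclic.

We estimate the derivatives of $h$. Fix $k\ge1$ and $z_0$ in $\D$, and set $v_0=v(z_0)$, $Y=|v_0|$, and $\tau=\min(k,Y)$. In the disk $|z-z_0|\le\tau/(2Y^2)$ we have $|v-v_0|\le\tau/2$. Since $\Real v_0>0$, it follows that
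\[ |\rho_j+v|\ge\max(\rho_j,Y)-\tau/2\ge\max(\rho_j,Y)\,e^{-\tau/\rho_j} \]
in this disk, whence $|h|\le e^{Ck}\min(1,\rho_k/Y)^{2k}$. Cauchy's estimate gives
\[ |h^{(k)}(z_0)|\le k!\,(2Y^2/\tau)^k\,e^{Ck}\min(1,\rho_k/Y)^{2k}. \]
This is at most $(C\rho_k)^{2k}$ if $Y\ge k$ and at most $(Ck)^{2k}$ if $Y<k$. As $k\le\rho_k\sum_j1/\rho_j$, we get $\|h^{(k)}\|_\infty\le(C\rho_k)^{2k}$. Finally, $j^k\le e^kj(j-1)\cdots(j-k+1)$ for $j\ge k$, and so
\[ m_k(f)\le k^k\|h\|_\infty+e^k\|h^{(k)}\|_\infty\le(C\rho_k)^{2k}. \qedhere \]
\end{proof}

\section{Dilations of functions of bounded variation}

Let $\varphi$ be odd, $2$-periodic, and of bounded variation on a period. Writing $e(x)=e^{2\pi ix}$ and integrating by parts, we find that
\begin{equation}\label{stieltjes}
c_n:=na_n=\int_{\RR/\ZZ}e(nx)\,d\nu(x),
\end{equation}
where the even measure $\nu$ is a constant multiple of the derivative of $\varphi(2x)$. In particular, $a_n=O(1/n)$. By Theorem~1', \emph{the dilations of $\varphi$ are complete if and only if $a_1\neq0$ and $f(s)\ne0$ for $\sigma>0$.}

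This condition becomes very rigid when $\varphi$ has a jump, that is, when $\nu$ has an atom. Note that there is a jump as soon as $\varphi(0+)$ or $\varphi(1-)$ is nonzero.

\begin{theorem}\label{three}
Suppose that $\varphi$ is of bounded variation and has at least one jump. Then its dilations are complete in $L^2(0,1)$ if and only if
\[ f(s)=A(s)L(s+1,\chi), \]
where $\chi$ is a primitive Dirichlet character and $A$ is a Dirichlet series that converges absolutely for $\sigma>-1$, has nonzero constant term, and has no zeros in $\sigma>0$.

In this case, $\varphi$ is the sum of a linear function and a pure jump function, and all its jumps are at rational points. If there are finitely many jumps in a period, then $A$ is a Dirichlet polynomial.
\end{theorem}

The constant function $1$ counts as a primitive character. For periodic $(c_n)$, the necessity of such a factorization follows from a theorem of Saias and Weingartner \cite{SW}; see \cite{DG2} for the corresponding step functions. Righetti \cite{Ri} proved that $\sum_ne(n\beta)n^{-s}$ has zeros in $\sigma>1$ when $\beta$ is irrational. The next lemma handles all measures $\nu$ at once.

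For a bounded function $w$ on the primes and a bounded sequence $c$, we set
\[ (T_wc)_n=\lim_{X\to\infty}\frac1{\log\log X}\sum_{p\le X}\frac{w(p)c_{np}}{p}, \]
provided that the limit exists for every $n$. We denote Dirichlet convolution by $*$ and recall that it has no zero divisors.

\begin{lemma}\label{euler}
Suppose that $c$ is bounded and that the lift $F$ of $\sum_nc_nn^{-1-s}$ is zero-free. If $T_wc$ and $T_w^2c$ exist, then
\[ c*T_w^2c=T_wc*T_wc . \]
\end{lemma}

\begin{proof}
We may assume that $|w|\le1$. Fix $N$ and $z$ in $\D^N$. For a bounded sequence $b$, set $E(b)=\sum_nb_nz(n)/n$, the sum being over the integers composed of the first $N$ primes. Choose $p_N<X<X'$ such that
\[ 1\le S:=\sum_{p_N<p\le X}\frac1p\le S':=\sum_{X<p\le X'}\frac1p . \]
We evaluate $F$ at the point whose first $N$ coordinates are given by $z$ and whose coordinate corresponding to a prime $p>p_N$ is $\xi w(p)/S$ if $p\le X$, $\eta w(p)/S'$ if $X<p\le X'$, and $0$ otherwise. This defines a function $\Phi(\xi,\eta)$ without zeros in the bidisk $|\xi|,|\eta|<S$, and $\Phi(0,0)=E(c)\ne0$.

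Comparison with an Euler product shows that $|\Phi|\le Ce^{4S}$. By Carath\'eodory's estimate, the coefficient of $\xi\eta$ in $\log\Phi$ is therefore $O(1/S)$. In other words,
\[ \Phi\Phi_{\xi\eta}-\Phi_\xi\Phi_\eta=O(1/S) \]
at the origin, uniformly in $X$ and $X'$. Letting first $X'$ and then $X$ tend to infinity, we obtain $E(c)E(T_w^2c)=E(T_wc)^2$ by dominated convergence. Since $N$ and $z$ are arbitrary, this is the asserted identity.
\end{proof}

\begin{proof}[Final part of the proof of Theorem~\ref{three}]
Sufficiency follows from Theorem~1', because $L(s+1,\chi)\ne0$ for $\sigma>0$. Assume then that the dilations are complete, so that $F$ is zero-free.

We use weights $w(p)=e(-\beta_0p)\omega(p)$ with $\beta_0$ real and $\omega$ periodic. The limit
\[ W(x)=\lim_{X\to\infty}\frac1{\log\log X}\sum_{p\le X}\frac{w(p)e(px)}p \]
exists for every $x$. If $x-\beta_0$ is irrational, it is $0$, by Vinogradov's theorem \cite{V} that $\sum_{p\le X}e(py)=o(\pi(X))$ for irrational $y$. Otherwise it is an average over reduced residue classes, by the equidistribution of the primes among these classes. From \eqref{stieltjes} and dominated convergence we get
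\begin{equation}\label{Tw}
(T_wc)_n=\int_{\RR/\ZZ}W(nx)\,d\nu(x).
\end{equation}
The integrand vanishes off a countable set, so only the atoms of $\nu$ contribute.

Suppose that $\nu$ has an atom at an irrational point $\beta$. The sequence
\[ B_k=\sum_{r\in\QQ/\ZZ}\nu(\{\beta+r\})e(kr) \]
has mean value $\nu(\{\beta\})$, so $B_k\ne0$ for some $k\ge1$. Take $\beta_0=k\beta$, and let $\omega$ be the indicator function of the class $1$ modulo $q$. With $\phi$ denoting Euler's function, we have $|W|\le1/\phi(q)$, and $W(k\beta+kr)=e(kr)/\phi(q)$ when $qr$ is an integer. By \eqref{Tw}, $\phi(q)(T_wc)_k\to B_k$ when $q$ runs through the factorials. We may thus fix $q$ such that $T_wc\ne0$. On the other hand, the sets $\{x:\ nx-k\beta\in\QQ\}$, $n\ge1$, are pairwise disjoint. Hence $T_wc$ is summable and $T_w^2c=0$. This contradicts Lemma~\ref{euler}.

So $\nu$ has an atom at a rational point. For a primitive character $\chi$ of conductor $q_0$ and a multiple $q$ of $q_0$, set
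\[ \gamma_q=\frac1{\phi(q)}\sum_{a}\chi(a)\nu(\{a/q\}),\qquad \tau_q(n)=\sum_a\overline{\chi}(a)e(an/q), \]
where $a$ runs over the reduced residues modulo $q$. By orthogonality of characters, we can choose $\chi$ such that some $\gamma_q$ is nonzero. As $\nu$ is even, $\chi$ is then even. Note also that $\sum_q\phi(q)|\gamma_q|<\infty$.

We now take $w=\overline\chi$. For a reduced fraction $a/q$, the value $W(na/q)$ is $\chi(a)\tau_q(n)/\phi(q)$ if $q_0$ divides $q$, and it is $0$ otherwise since $\chi$ is primitive. Thus \eqref{Tw} becomes
\[ T_wc=\sum_{q_0|q}\gamma_q\tau_q . \]
This sequence is nonzero, because the mean value of $(T_wc)_ne(-n/q)$ is $\gamma_q$. Moreover, $\tau_q(np)=\chi(p)\tau_q(n)$ when $p$ does not divide $q$, whence $T_w^2c=T_wc$. Cancelling $T_wc$ in Lemma~\ref{euler}, we arrive at
\begin{equation}\label{structure}
c=\sum_{q_0|q}\gamma_q\tau_q .
\end{equation}
It follows that $\nu$ differs from the even discrete measure $\sum_q\gamma_q\sum_a\overline\chi(a)\delta_{a/q}$ by a multiple of Lebesgue measure. This gives the stated form of $\varphi$.

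Finally, write $q=q_0l$. Detecting the condition $(a,l)=1$ with the M\"obius function $\mu$, we obtain the standard formula
\[ \tau_q(n)=\tau_{q_0}(1)\sum_{k|(l,n)}k\,\mu(l/k)\overline\chi(l/k)\chi(n/k). \]
Hence \eqref{structure} says that $f(s)=A(s)L(s+1,\chi)$ with
\[ A(s)=\tau_{q_0}(1)\sum_{l=1}^\infty\gamma_{q_0l}\sum_{k|l}\mu(l/k)\overline\chi(l/k)k^{-s}. \]
This series converges absolutely for $\sigma>-1$ since $\sum_q\phi(q)|\gamma_q|<\infty$, and it is finite if $\nu$ has finitely many atoms. Its constant term is $a_1\ne0$, and by Theorem~1' it has no zeros in $\sigma>0$.
\end{proof}

Kozlov \cite{K} asked for which $\theta$ the dilations of the indicator function of $(0,\theta)$ are complete. For rational $\theta$, the answer is due to Dan and Guo \cite{DG2}. Theorem~\ref{three} covers every $\theta$.

\begin{corollary}
Let $0<\theta\le1$. The dilations of the indicator function of $(0,\theta)$ are complete in $L^2(0,1)$ if and only if $\theta$ equals $1/2$, $2/3$, or $1$.
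\end{corollary}

\begin{proof}
Here $c_n$ is a positive multiple of $1-\cos\pi n\theta$. If the dilations are complete, then Theorem~\ref{three} shows that $\theta/2$ is a reduced fraction $a/q$ and that $c_p=\chi(p)c_1$ for all large primes $p$. Since $c_p\ge0$ and $c_1>0$, we get $c_p=c_1$, that is, $p\equiv\pm1\pmod q$. Dirichlet's theorem forces $\phi(q)\le2$, so $\theta$ is $1$, $2/3$, $1/2$, or $1/3$. In these four cases, $f(s)/\zeta(s+1)$ is a constant multiple of respectively
\[ 1-2^{-1-s},\qquad 1-3^{-1-s},\qquad(1+2^{-s})(1-2^{-1-s}),\qquad 1+2^{-s}+3^{-s}-6^{-s}. \]
The first three polynomials have no zeros in $\sigma>0$. The lift of the fourth vanishes at $z_1=z_2=1-\sqrt2$.
\end{proof}

\end{document}
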